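\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{remark}[Def]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\en}{\mathfrak e}
\newcommand{\heat}{(\partial_t-\Delta)}

\title{Type II singularities and uniqueness for the harmonic map heat flow into high-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution of the supercritical harmonic map heat flow can blow up, and weak solutions issuing from a singularity need not be unique. We study maps $\R^n\to S^k$ with no symmetry and with $n$ arbitrary. We prove that, once $k$ exceeds an absolute constant, the only stable singularity models are two equator maps, so that stable blow-up is of Type II. We then prove that the flow has a unique continuation through every singularity modelled on an equator map of large codimension, whether or not the singularity is isolated, and that all nearby singularities are again modelled on equator maps. Thus the flow into a high-dimensional sphere is well posed through its stable singularities. We also give a scale invariant condition on the initial map which guarantees uniqueness for all time and is compatible with blow-up. The proofs rest on the fact that a small deficit in the Gaussian Poincar\'e inequality propagates to all smaller scales, with constants independent of the dimensions.
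\end{abstract}

\section{Introduction}

The Dirichlet energy of a map $F:M\to N$ between Riemannian manifolds is
\[
 E(F)=\frac12\int_M|\nabla F|^2\,dV_M .
\]
Eells and Sampson \cite{ES} introduced its gradient flow in order to deform a given map into a harmonic one. For maps $\R^n\to S^k\subset\R^{k+1}$, which are the subject of this paper, the flow reads
\begin{equation}\label{HM}
 \partial_tF=\Delta F+|\nabla F|^2F,\qquad F(\cdot,0)=F_0 .
\end{equation}
We always take $F_0$ smooth, with bounded derivatives and with $\nabla F_0\to0$ at infinity.

Solutions of \eqref{HM} may blow up in finite time \cite{CG}. They can be continued as weak solutions by letting $\delta\to0$, along a subsequence, in the Ginzburg--Landau equation
\begin{equation}\label{GL}
 \partial_tF=\Delta F+\delta^{-2}(1-|F|^2)F ,
\end{equation}
see \cite{Chen,CS}. We use the name \emph{limit flow} for any limit of solutions of \eqref{GL} or of smooth solutions of \eqref{HM}, with initial data converging to $F_0$. A limit flow carries energy measures $\mu_t\ge|\nabla F|^2dx$ and obeys the monotonicity formula of Struwe \cite{Struwe}. Its parabolic blow-ups at a singular point are backward self-similar and are called \emph{tangent flows}. Precise definitions are given in Section~\ref{sec:prelim}. A blow-up at time $T$ is of Type I if $\sqrt{T-t}\,\|\nabla F(t)\|_\infty$ stays bounded, and of Type II otherwise. There are two basic questions: which singularities are stable, and does the initial map determine the flow after they have formed?

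For $n\ge3$ most of what is known concerns corotational maps $\R^d\to S^d$. In dimensions $3\le d\le6$ there are smooth self-similar solutions \cite{Fan}, one of which is stable \cite{BDS,AKS}. In the same dimensions uniqueness can fail for singular data, even under the local energy inequality \cite{GR,GGM}; see also \cite{Ilmanen,BB,Li1}. For $d\ge7$ there are no smooth corotational self-similar solutions \cite{BW}. Biernat and Seki \cite{BS}, following the formal analysis in \cite{Biernat}, constructed Type II solutions in these dimensions, and proposed the study of blow-up mechanisms as a way to understand the loss of uniqueness. Stable corotational Type II solutions were obtained in \cite{GIN,Ghoul}. Germain, Ghoul and Miura \cite{GGM} proved that for $d\ge7$ the scalar corotational equation has at most one bounded solution with given data.

Without symmetry, uniqueness is known under smallness or integrability conditions which make the solution smooth for positive times, see for instance \cite{Wang,HW}. The stability of smooth self-similar solutions was studied by Zhang \cite{Zhang} and by Boling, Kelleher and Streets \cite{BKS}, following the work of Colding and Minicozzi \cite{CM} on mean curvature flow. In \cite{BKS} the entropy of a stable self-similar solution into a sphere is bounded from above.

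Here we answer both questions, without symmetry, for spheres of large dimension. The answer involves the \emph{equator maps}. Up to orthogonal transformations of the domain and the target, the equator map of codimension $d\ge3$ is the static flow
\[
 x=(x',x'')\in\R^d\times\R^{n-d}\ \longmapsto\ \Bigl(\frac{x'}{|x'|},0\Bigr)\in S^{d-1}\subset S^k,
\]
with $\mu_t=|\nabla F|^2dx$ for almost every $t$. For $n=k=d$ it is the model of the singularities in \cite{BS}.

\begin{Thm}\label{th:main}
There is an absolute constant $d_0$ with the following property. Let $n$ and $k$ be arbitrary, let $F$ be a limit flow on $[0,T_1)$ with initial map $F_0$, and let $0<T<T_1$. Suppose that at each singular point with $t\le T$ some tangent flow is an equator map of codimension at least $d_0$. Then there is $T'>T$ such that:
\begin{enumerate}
\item[(a)] every limit flow with initial map $F_0$ coincides with $F$ for $t<T'$;
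\item[(b)] every tangent flow at every singular point with $t<T'$ is an equator map, and $\mu_t=|\nabla F|^2dx$ for almost every $t<T'$;
\item[(c)] if the first singular time $T_*$ is less than $T'$, then the blow-up is of Type II. More precisely, for some $c>0$ and all $t<T_*$ close to $T_*$,
\[
 \sup_{t'\le t}\|\nabla F(t')\|_\infty\ge c\,(T_*-t)^{-9/10}.
\]
\end{enumerate}
\end{Thm}

In particular the whole family of solutions of \eqref{GL} converges beyond the singular time, and the continuation depends continuously on the initial map.

To state the second result, write a tangent flow as $U(x/\sqrt{-2t})$ and let $\E$ denote the integral against the standard Gaussian probability measure on $\R^n$. The second variation of the Gaussian energy at $U$ is
\[
 \J(w)=\E\bigl(|\nabla w|^2-|\nabla U|^2|w|^2\bigr),\qquad w\cdot U=0 .
\]
Translations in space produce eigenfields of $\J$ with eigenvalue $-1$. Translation in time produces one with eigenvalue $-2$, unless the flow is static. We call a tangent flow \emph{stable} if it has no faster instabilities than these symmetries allow. By this we mean that there is a field $Z$ with $\E|Z|^2\le1$ such that
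\begin{equation}\label{stable}
 \J(w)\ge-\E|w|^2-(\E\, w\cdot Z)^2
\end{equation}
for all smooth tangent fields $w$ compactly supported where $U$ is smooth. As part of the definition we require that $\mu_t=|\nabla F|^2dx$ for almost every $t$, and that $U$ be smooth outside a closed set of zero $\mathcal H^{n-4}$ measure (empty if $n\le4$).

\begin{Thm}\label{th:stable}
There is an absolute constant $k_0\ge d_0$ such that, for $k\ge k_0$ and every $n$, a tangent flow at a singular point is stable if and only if it is an equator map of codimension $k$ or $k+1$. Consequently there are no stable singularities if $n<k$, and Theorem~\ref{th:main} applies whenever each singular point with $t\le T$ has a stable tangent flow.
\end{Thm}

The third result makes no assumption about the singularities. We write $P_\tau=e^{\tau\Delta}$.

\begin{Thm}\label{th:global}
There is an absolute constant $\varepsilon_0>0$ such that, for all $n$ and $k$, the condition
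\begin{equation}\label{data}
 \tau\bigl(P_\tau|\nabla F_0|^2-|P_\tau\nabla F_0|^2\bigr)(x)\le\varepsilon_0
 \qquad\text{for all }x\in\R^n,\ \tau>0
\end{equation}
implies that there is exactly one limit flow $F$ on $[0,\infty)$ with initial map $F_0$. It satisfies (a)--(c) of Theorem~\ref{th:main} with $T'=\infty$.
\end{Thm}

\begin{remark}
Condition \eqref{data} restricts the variance of the gradient and not its size. Unlike the usual smallness conditions, it allows blow-up. For large $d$ it holds for the inverse stereographic projection $\R^d\to S^d$ and for its non-symmetric perturbations, and these maps develop singularities (Corollary~\ref{cor:example}).
\end{remark}

\begin{remark}
For smooth profiles \eqref{stable} is weaker than the $\mathcal F$-stability of \cite{Zhang,BKS}. The bound on the singular set in our definition is weaker than the one known for stable stationary harmonic maps into high-dimensional spheres \cite{LW2,Li2}. Stability is a linear condition, and we do not prove that generic initial maps produce only stable singularities. The constants $d_0$ and $k_0$ are not computed, and the method does not reach the value $7$ suggested by the corotational theory.
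\end{remark}

\begin{remark}
Theorem~\ref{th:main} plays the role which mean convex neighbourhoods and non-fattening play for mean curvature flow \cite{HeW,CHH}, but we do not classify ancient solutions. We follow instead the deficit in the Gaussian Poincar\'e inequality, a relative of Poon's frequency \cite{Poon}, and build from it a supersolution which is infinite exactly on the singular set. Comparing two solutions through a positive supersolution goes back to J\"ager and Kaul \cite{JK}. In the proof of Theorem~\ref{th:stable} we combine conformal vector fields, the Bochner formula and a Kato inequality, as in \cite{SU,LW2}; conformal fields are also used in \cite{BKS}. Splitting a map into its mean, its linear part and a remainder is used for stable cones in \cite{Li2}. The scalar operator of Section~\ref{sec:tangent} is the Gaussian version of the one defining the spectral index in \cite{KS}.
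\end{remark}

\section{Formal derivation of the blow-up mechanism}\label{sec:formal}

Fix a point $z=(x,t)$ and look back at the solution over a time $\tau>0$ in the similarity variables
\begin{equation}\label{sim}
 U(y,s)=F(x+\sqrt{2\tau}\,y,\,t-\tau),\qquad s=-\log\tau .
\end{equation}
Equation \eqref{HM} becomes
\begin{equation}\label{eqU}
 2\partial_sU=LU+|\nabla U|^2U,\qquad L=\Delta-y\cdot\nabla .
\end{equation}
The eigenfunctions of $-L$ are the Hermite polynomials, with eigenvalues $0,1,2,\dots$. We separate the first two levels by writing
\begin{equation}\label{split}
 U=m+Ay+R,\qquad m=\E U,\quad A=\E\nabla U,\qquad \beta=|m|^2,\quad \alpha=1-\beta .
\end{equation}
Thus $\alpha$ is the variance of $U$. The notation \eqref{sim}--\eqref{split} is used throughout. The rest of this section is heuristic and is not used in the proofs.

If $A$ has many small singular values, then $|m+Ay|^2$ is almost constant on most of Gaussian space. An affine map can therefore be almost sphere-valued. Dropping $R$, we find $|\nabla U|^2=|A|^2=\alpha$, and the mean of \eqref{eqU} gives $2m'=\alpha m$. Hence $\beta'=\alpha\beta$, or
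\begin{equation}\label{logistic}
 \alpha(z,\tau)=\frac{\tau}{\tau+\rho(z)},
\end{equation}
where $\rho(z)$ is a constant of integration. It is the time scale below which the solution is regular at $z$, and it vanishes at singular points. For the equator map $\rho\approx|x'|^2/2d$.

Put $W=1/\rho$. Letting $\tau\to0$ in \eqref{logistic}, and using that $m$ solves the heat equation in $z$ when $t-\tau$ is fixed, we obtain to leading order
\begin{equation}\label{formalW}
 |\nabla F|^2=\tfrac12W,\qquad \heat W=W^2 .
\end{equation}
So $W$ is a supersolution of $\partial_t-\Delta-|\nabla F|^2$, with a factor of two to spare. This operator controls the distance between two solutions. Since $W$ is infinite on the singular set while the distance is bounded, the singular set cannot act as a source, and uniqueness should follow. We shall prove \eqref{logistic} and the relevant halves of \eqref{formalW}, up to small errors, assuming only that $R$ is small at one scale.

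\section{Preliminaries}\label{sec:prelim}

Norms of tensors are Hilbert--Schmidt norms, $\|\cdot\|$ is the Gaussian $L^2$ norm, and $V=|\nabla F|^2$. Constants $C$ and $c$ are absolute unless a dependence is indicated.

An \emph{approximate solution} is a smooth solution of \eqref{HM}, or of \eqref{GL} with $|F|\le1$, whose derivatives are bounded on compact time intervals. Its energy density is $\en=|\nabla F|^2$ in the first case and $\en=|\nabla F|^2+(1-|F|^2)^2/2\delta^2$ in the second. The Bochner formula gives
\begin{equation}\label{bochner}
 \heat V\le2V^2\quad\text{for \eqref{HM}},\qquad \heat\en\le4\en^2\quad\text{for \eqref{GL}}.
\end{equation}
For the second inequality put $N=(1-|F|^2)/\delta^2$ and compute $\heat\en\le4NV-2N^2|F|^2$. If $|F|^2\ge\frac12$, this is at most $4V^2$. Otherwise $N\le4(\en-V)$, and it is at most $16V(\en-V)\le4\en^2$.

For a family of measures $\mu_t$ we define the Gaussian energy
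\[
 D(z,\tau)=2\tau\,(P_\tau\mu_{t-\tau})(x).
\]
It equals $\E|\nabla U|^2$ when $\mu_{t-\tau}=V\,dx$.

\begin{Def}
A limit flow on an interval $I$ is a map $F$, together with measures $\mu_t$, obtained as follows. There are approximate solutions $F_j$ on intervals exhausting $I$, with $\delta_j\to0$ in the case of \eqref{GL}, such that $F_j(t)\to F(t)$ in $L^2_{loc}$ and $\en_j(t)dx\to\mu_t$ for each $t\in I$. Their Gaussian energies are required to be bounded, uniformly in $j$ and $x$, for $t$ and $\tau$ in bounded sets. The flow has initial map $F_0$ if $I=[0,T_1)$ and the maps $F_j(0)$ are sphere-valued, have uniformly bounded gradients and converge to $F_0$ in $C^1_{loc}$.
\end{Def}

We denote the bound on the Gaussian energies by $\Lambda$. It implies $\mu_t(B_\ell)\le C(n,\Lambda)\ell^{n-2}$ for balls of bounded radius $\ell$. We use the following standard facts \cite{Struwe,Chen,CS,LW1}.

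\begin{enumerate}
\item[(i)] Each $F_0$ has a limit flow on $[0,\infty)$. Every limit flow is a sphere-valued $H^1_{loc}$ weak solution of \eqref{HM}, and $\mu_t\ge V\,dx$.
\item[(ii)] For fixed $z$, with $D$ regarded as a function of $s$,
\begin{equation}\label{mono}
 D(s')+4\int_s^{s'}\|\partial_sU\|^2\le D(s),\qquad s<s'.
\end{equation}
In particular the density $\Theta(z)=\lim_{\tau\to0}D(z,\tau)$ exists.
\item[(iii)] Every sequence of parabolic dilations about $z$, with scales tending to zero, has a subsequence converging to a limit flow on $(-\infty,0)$, called a tangent flow. Its Gaussian energy is bounded at all centres and scales, and equals $\Theta(z)$ at all scales about the origin. By \eqref{mono} it has the form $U(x/\sqrt{-2t})$.
\end{enumerate}

We need Struwe's small energy theorem with a threshold that does not depend on the dimension. The usual proof gives this.

\begin{Lem}\label{lem:eps}
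Let $\varepsilon_*=1/30$. If $D(z,\tau)\le\varepsilon_*$, then near $z$ the flow is smooth and $\mu_t=V\,dx$. Moreover $|\nabla^iF(z)|\le C(i,n,k,\Lambda)\tau^{-i/2}$.
\end{Lem}

\begin{proof}
Scale so that $\tau=1$. On the fixed time slice $t-1$, the Gaussian energy is Lipschitz in the centre, with a constant depending on $n$ and $\Lambda$. By monotonicity, for large $j$ the Gaussian energy $D_j$ of $F_j$ is at most $2\varepsilon_*$ at all scales below $\frac12$ and all centres in a neighbourhood of $z$ of size $c(n,\Lambda)$.

We claim that this bounds $\en_j$ by a constant $C(n,k,\Lambda)$ on a smaller neighbourhood. Otherwise point selection yields approximate solutions with the same bound on $D_j$, and points $z_j$ with $M_j=\en_j(z_j)\to\infty$, such that $\en_j\le2M_j$ on backward cylinders about $z_j$ of radius much larger than $M_j^{-1/2}$. There $\heat\en_j\le8M_j\en_j$. Comparison with the heat equation over the time $1/8M_j$ gives
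\[
 1\le4e\,D_j(z_j,1/8M_j)+o(1)\le8e\,\varepsilon_*+o(1),
\]
which is false. Once $\en_j$ is bounded, the strong convergence of the energy and the higher estimates are those of \cite{CS}.
\end{proof}

The \emph{singular set} is $\Sigma=\{\Theta>0\}$. By Lemma~\ref{lem:eps} it is closed, and $\Theta\ge\varepsilon_*$ on it. Our central quantity is the \emph{Poincar\'e deficit}
\[
 Q(z,\tau)=D(z,\tau)-\alpha(z,\tau).
\]
It depends only on the time slice $t-\tau$. For a fixed slice it is continuous in $z$, and it passes to the limit under convergence to a tangent flow. By the deficit of a tangent flow we mean the constant $Q(0,\tau)$. For the equator map of codimension $d$ we have $m=0$, so
\begin{equation}\label{Qeq}
 Q=(d-1)\,\E|y'|^{-2}-1=\frac1{d-2}.
\end{equation}
Finally, let $\kappa^2=\max_{|\xi|=1}\operatorname{Var}(U\cdot\xi)$ be the top eigenvalue of the covariance of $U$. The next lemma says that a map with small deficit is almost affine and varies little in each single direction of the target.

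\begin{Lem}\label{lem:hermite}
We have $\|R\|^2\le\frac12\|\nabla R\|^2\le Q$ and
\[
 \alpha-Q\le|A|^2\le\alpha\le\E|\nabla U|^2\le\alpha+Q .
\]
If $Q\le1$, then $\kappa^2\le C\sqrt Q$.
\end{Lem}

\begin{proof}
The Hermite expansion gives $\alpha=|A|^2+\|R\|^2$, $\E|\nabla U|^2=|A|^2+\|\nabla R\|^2$ and $\|\nabla R\|^2\ge2\|R\|^2$. Together with $D\ge\E|\nabla U|^2$ this proves the first statements.

Put $X=m+Ay$. As $|U|=1$, we have $\E\bigl||X|^2-1\bigr|\le2\|R\|\le2\sqrt Q$. Let $\xi$ be a unit eigenvector of $AA^T$ for its top eigenvalue $g$. Then $X\cdot\xi=m\cdot\xi+\sqrt g\,N$, where $N$ is a standard normal variable independent of the components of $X$ orthogonal to $\xi$. Condition on those components and average over $N\mapsto-N$. This gives
\[
 \E\bigl||X|^2-1\bigr|\ge g\,\inf_{b\in\R}\E|N^2-b|=cg .
\]
Hence $\kappa^2\le g+\|R\|^2\le C\sqrt Q$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

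We first state four a priori estimates and deduce the theorems from them. The estimates are proved in Sections~\ref{sec:hermite}--\ref{sec:tangent}. The thresholds $\varepsilon$ in them depend only on $\eta$, and not on $n$, $k$ or $\Lambda$.

\begin{Prop}\label{prop:ode}
For each $\eta>0$ there is $\varepsilon>0$ such that, if $Q(z,\tau_0)\le\varepsilon$, then for some $\rho=\rho(z)\in[0,\infty]$
\begin{equation}\label{pinch}
 \Bigl|\alpha(z,\tau)-\frac\tau{\tau+\rho}\Bigr|+Q(z,\tau)+\kappa(z,\tau)^2\le\eta,\qquad 0<\tau\le\tau_0 .
\end{equation}
The flow need only be defined on $[t-\tau_0,t)$.
\end{Prop}

\begin{Prop}\label{prop:W}
For each $\eta>0$ there is $\varepsilon>0$ with the following property. Write $\theta=t-t_0$ and suppose that $Q(z,\theta)\le\varepsilon$ for all $z\in\R^n\times(t_0,t_1)$. Then $\mu_t=V\,dx$ for almost every $t\in(t_0,t_1)$. Moreover there is a lower semicontinuous function $W\ge1/\theta$ on $\R^n\times(t_0,t_1)$ which is infinite exactly on $\Sigma$, is smooth elsewhere, and satisfies outside $\Sigma$
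\begin{subequations}\label{W}
\begin{gather}
 \heat W\ge(1-\eta)W^2-C\theta^{-2},\qquad |\nabla W|^2\le\eta W^3,\label{W1}\\
 2V\le(1+\eta)W+3\theta^{-1},\label{W2}\\
 cW\le\rho^{-1}+\theta^{-1}\le CW,\qquad |\nabla^iF|\le C(i,n,k,\Lambda)W^{i/2}.\label{W3}
\end{gather}
\end{subequations}
Here $\rho(z)$ satisfies \eqref{pinch} with $\tau_0=\theta$.
\end{Prop}

\begin{Prop}\label{prop:rigid}
There is an absolute constant $\varepsilon_1>0$ such that a tangent flow at a singular point with deficit $Q\le\varepsilon_1$ is an equator map.
\end{Prop}

\begin{Prop}\label{prop:stable}
If $k$ exceeds an absolute constant, a stable tangent flow at a singular point has deficit $Q\le Ck^{-1/2}$.
\end{Prop}

For the rest of this section fix $\varepsilon\le\varepsilon_1$ so that Proposition~\ref{prop:W} holds with $\eta=1/100$. Let $\varepsilon'\le\varepsilon_*$ be a threshold in Proposition~\ref{prop:ode} for $\eta=\varepsilon$. Both numbers are absolute.

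\begin{Lem}\label{lem:conclusion}
Let $F$ be a limit flow with initial map $F_0$. Suppose that for some $\tau_*>0$
\begin{equation}\label{H}
 Q(z,\tau)\le\varepsilon\qquad\text{whenever }0<t<T'\text{ and }\tau\le\min(t,\tau_*).
\end{equation}
Then (a)--(c) of Theorem~\ref{th:main} hold.
\end{Lem}

\begin{proof}
Part (b) follows at once from Propositions~\ref{prop:W} and \ref{prop:rigid}. For the other parts note that, by \eqref{W1}, \eqref{W2}, the bound $W\ge1/\theta$ and the concavity of $W\mapsto W^q$,
\begin{equation}\label{super}
 \heat W^q\ge(V-C_0/\theta)\,W^q,\qquad \tfrac59\le q\le1,
\end{equation}
with an absolute constant $C_0$.

\emph{Uniqueness.} Let $\widetilde F$ be another limit flow with initial map $F_0$. By \eqref{bochner} both flows have bounded gradient for a short time, so they agree for a short time. Suppose that they agree on $[0,t_*]$, and let $t_0<t_*$ be a time with $\mu_{t_0}=\widetilde\mu_{t_0}$. Put $t_1=\min(t_0+\tau_*,T')$, decreasing $T'$ if $\widetilde F$ ends earlier. The hypothesis of Proposition~\ref{prop:W} involves only the slice $t_0$. It therefore holds for both flows and provides functions $W$ and $\widetilde W$.

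Let $w=F-\widetilde F$. Outside $\Sigma\cup\widetilde\Sigma$ we have
\[
 w\cdot\heat w=(V+\widetilde V)(1-F\cdot\widetilde F)=\tfrac12(V+\widetilde V)|w|^2 ,
\]
so $|w|$ is a subsolution of $\partial_t-\Delta-\frac12(V+\widetilde V)$. By \eqref{super} with $q=1$ and the concavity of the geometric mean,
\[
 \Phi=\theta^{C_0}(W\widetilde W)^{1/2}
\]
is a supersolution of the same operator.

For $\nu>0$ consider $Y=(|w|-\nu\Phi)_+$ on $\R^n\times[t_*,t_1)$. Since $|w|\le2$ and $W,\widetilde W\ge1/\theta$, both $W$ and $\widetilde W$ are bounded on $\{Y>0\}$. By lower semicontinuity $Y$ vanishes near $\Sigma\cup\widetilde\Sigma$, and by \eqref{W2} the potential $V+\widetilde V$ is bounded on $\{Y>0\}$. Thus $Y$ is bounded, vanishes at $t_*$, and satisfies $\heat Y\le C_\nu Y$ in distributions on the whole strip, for some finite $C_\nu$. Hence $Y=0$.

Letting $\nu\to0$ gives $F=\widetilde F$ outside $\Sigma\cup\widetilde\Sigma$. This set is Lebesgue null (see the end of Section~\ref{sec:W}), so the flows agree up to time $t_1$. Also $\mu_t=V\,dx=\widetilde\mu_t$ for almost every $t\in(t_0,t_1)$. We can therefore start with $t_0=0$ and advance $t_0$ by at least $\tau_*/2$ at each step until we reach $T'$.

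\emph{Blow-up rate.} In this part constants may depend on the flow. Far from the origin $D(z,t)$ is small, because $\nabla F_0\to0$. So by Lemma~\ref{lem:eps} the function $K(t)=\sup_{t'\le t}\|V(t')\|_\infty$ is finite for $t<T_*$. It is continuous and tends to infinity as $t\to T_*$.

Apply Proposition~\ref{prop:W} with a fixed $t_0$ slightly less than $T_*$, and consider times close to $T_*$. If $\rho\le\theta$, then $\frac13\le\alpha(z,\rho)\le2\rho K(t)$. Hence $W\le CK(t)$ by \eqref{W3}. The function $|\partial_tF|$ is a subsolution of $\partial_t-\Delta-V$, so \eqref{super} and the maximum principle give
\begin{equation}\label{Ft}
 |\partial_tF|\le CW^{5/9}\le CK(t)^{5/9}.
\end{equation}

Fix $t$ and put $\tau=1/(200K(t))$. As long as $F$ stays within $\frac1{10}$ of $F(t)$ in the supremum norm, we have $\sqrt{\alpha(\cdot,\tau)}\le\sqrt{2\tau K(t)}+\frac1{10}=\frac15$. Then $\rho\ge\tau$, and so $V\le MK(t)$ with an absolute $M\ge1$. Therefore $F$ must move by $\frac1{10}$ before $K$ reaches $2MK(t)$. By \eqref{Ft} this takes a time of at least $cK(t)^{-5/9}$. Thus $T_*-t\ge cK(t)^{-5/9}$, which is (c).
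\end{proof}

\noindent\textbf{The proof of Theorem~\ref{th:main}.}
Choose $d_0$ with $1/(d_0-2)<\varepsilon'$. Every point $z$ with $0<t\le T$ has a scale $\tau_z<t$ at which $Q(z,\tau_z)<\varepsilon'$. At a regular point this holds because $Q\le D\to0$, and at a singular point it follows from \eqref{Qeq}. The same inequality, computed on the same time slice, holds for all centres near $z$. Furthermore
\[
 Q(z,t)\le2t\,P_t|\nabla F_0|^2(x)<\varepsilon'
\]
if $t$ is small, or if $t\le T+1$ and $|x|$ is large. The remaining part of $\R^n\times[0,T]$ is compact, so finitely many of the above neighbourhoods cover it. Proposition~\ref{prop:ode} now gives \eqref{H} for some $T'>T$ and $\tau_*>0$, and Lemma~\ref{lem:conclusion} applies. \qed

\medskip
\noindent\textbf{The proof of Theorem~\ref{th:global}.}
On the initial slice $D=\E|\nabla U|^2$, so $Q(z,t)\le\|\nabla R\|^2\le2\varepsilon_0$ by \eqref{data}. Take $\varepsilon_0=\varepsilon'/2$. Proposition~\ref{prop:ode} gives \eqref{H} for all $T'$ and $\tau_*$. \qed

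\medskip
\noindent\textbf{The proof of Theorem~\ref{th:stable}.}
Let $k$ be large. By Propositions~\ref{prop:stable} and \ref{prop:rigid}, a stable tangent flow is an equator map. Its codimension satisfies $7\le d\le k+1$ by \eqref{Qeq}. It remains to decide which of these maps satisfy \eqref{stable}.

Put $r=|y'|$. The form $\J$ splits into a part tangent to $S^{d-1}$ and $k+1-d$ copies of the form of the scalar operator $-L-(d-1)r^{-2}$. Let
\[
 \gamma=\tfrac12\bigl(d-2-\sqrt{d^2-8d+8}\bigr)\in(1,2].
\]
On radial functions of $y'$ the scalar operator has the eigenvalues $2j-\gamma$, $j\ge0$, with ground state $r^{-\gamma}$ (see \cite{BS}, where the normalization differs by a factor of two). On spherical harmonics of positive degree it is nonnegative, and Hermite polynomials in $y''$ add nonnegative integers. So it has the simple eigenvalue $-\gamma<-1$, and the rest of its spectrum lies in $[-1,\infty)$.

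If $d\le k-1$, there is a nonzero normal field $w=r^{-\gamma}\xi$, with $\xi$ constant, which is orthogonal to $Z$. After a cut-off it violates \eqref{stable}. Hence $d=k$ or $d=k+1$.

Conversely, the Jacobi operator of the identity map of $S^{d-1}$ has lowest eigenvalue $-(d-3)$ \cite{Smith}. For fields tangent to $S^{d-1}$ this gives
\[
 \J(w)\ge\E\bigl(|\partial_rw|^2-(d-3)r^{-2}|w|^2\bigr)\ge-\|w\|^2,
\]
because $f=1/r$ is a positive solution of $-Lf-(d-3)r^{-2}f=-f$. Thus \eqref{stable} holds with $Z=0$ if $d=k+1$. If $d=k$, it holds with $Z$ equal to $\sqrt{\gamma-1}$ times the normalized ground state. \qed

\medskip
We close this section by showing that Theorem~\ref{th:global} covers solutions which do blow up.

\begin{Cor}\label{cor:example}
There is an absolute constant $c_0>0$ such that, for $d\ge5$, every initial map $F_0:\R^d\to S^d$ with $|x|^2|\nabla^2F_0|\le c_0d$ satisfies \eqref{data}. If in addition $F_0\to p$ and $|x||\nabla F_0|\to0$ at infinity, and $F_0$ has nonzero degree, then the flow blows up in finite time.
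\end{Cor}

The map $F_0=(2x,1-|x|^2)/(1+|x|^2)$ has $|x|^2|\nabla^2F_0|\le C\sqrt d$. For large $d$ it satisfies these hypotheses with ample room for perturbations.

\begin{proof}
By the Gaussian Poincar\'e inequality, the left side of \eqref{data} is at most $2\tau^2P_\tau|\nabla^2F_0|^2$. Since $P_\tau|x|^{-4}\le\bigl(4\tau^2(d-2)(d-4)\bigr)^{-1}$, it is at most $5c_0^2$.

Suppose that there are no singular points. By Duhamel's formula,
\[
 |F(z)-P_tF_0(x)|\le\int_0^tD(z,\tau)\frac{d\tau}{2\tau}.
\]
On a bounded time interval $D(z,\tau)\le\min(D(z,t),C\tau)$, with $C$ depending on the flow. So $F\to p$ at spatial infinity, locally uniformly in time, and the degree is constant. As $t\to\infty$ we have $D(z,t)\to0$ uniformly in $x$. Lemma~\ref{lem:eps}, applied with the initial slice, then gives $V\le C/t$, and hence $D(z,\tau)\le\min(D(z,t),C\tau/t)$. Therefore $F(t)\to p$ uniformly, which contradicts the nonzero degree.
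\end{proof}

\section{Estimates for Hermite coefficients}\label{sec:hermite}

In this section we prove Proposition~\ref{prop:ode}. The centre $z$ is fixed, and a prime denotes $d/ds$. By \eqref{mono}, $U$ is locally absolutely continuous in $s$ with values in Gaussian $L^2$. Hence $\beta$ and $\kappa^2$ are locally absolutely continuous too. The function $D$ may jump, but only downwards.

\begin{Lem}\label{lem:system}
Let $G=Q+\kappa^2$. Then
\begin{gather}
 |\beta'-\alpha\beta|\le C\sqrt{\beta QG}\quad\text{for almost every }s,\label{beta}\\
 G(s')\le G(s)+\int_s^{s'}\bigl(\tfrac14+C\sqrt\beta\bigr)G\quad\text{for }s<s'.\label{G}
\end{gather}
\end{Lem}

\begin{proof}
The mean of \eqref{eqU} is $2m'=\E|\nabla U|^2U$. Put $f=(U-m)\cdot m$, so that $\E f=0$, $|f|\le2\sqrt\beta$ and $\|f\|\le\kappa\sqrt\beta$. Then
\[
 \beta'=\E|\nabla U|^2(U\cdot m)=\beta\,\E|\nabla U|^2+\E\bigl(2A\cdot\nabla R+|\nabla R|^2\bigr)f .
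\]
Lemma~\ref{lem:hermite} gives $|\beta'-\alpha\beta|\le C\sqrt\beta\,(Q+\kappa\sqrt Q)$, which implies \eqref{beta}.

For \eqref{G} we compare $\partial_sU$ with a conformal vector field on the target. Set
\[
 m^\top=m-(m\cdot U)U,\qquad \Xi=\partial_sU-\tfrac12m^\top .
\]
Since $\partial_sU\cdot U=0$, we have $\E\,\partial_sU\cdot m^\top=\beta'/2$. Also $\|m^\top\|^2=\beta-\E(m\cdot U)^2\le\alpha\beta$. Hence
\[
 4\|\partial_sU\|^2\ge4\|\Xi\|^2+2\beta'-\alpha\beta .
\]
As $Q=D-1+\beta$, formulas \eqref{mono} and \eqref{beta} give, in integrated form,
\begin{equation}\label{Qprime}
 Q'\le-4\|\Xi\|^2+\alpha\beta-\beta'\le-4\|\Xi\|^2+C\sqrt\beta\,G .
\end{equation}

For a unit vector $\xi$,
\[
 \operatorname{Var}(U\cdot\xi)'=2\operatorname{Cov}(U\cdot\xi,\Xi\cdot\xi)-\operatorname{Cov}\bigl(U\cdot\xi,(m\cdot U)(U\cdot\xi)\bigr).
\]
The values of $(m\cdot U)(U\cdot\xi)$ at two points $y,\tilde y$ differ by at most $|m\cdot(U(y)-U(\tilde y))|+\sqrt\beta\,|\xi\cdot(U(y)-U(\tilde y))|$. Taking $y$ and $\tilde y$ independent, we see that this product has standard deviation at most $2\kappa\sqrt\beta$. Therefore
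\[
 (\kappa^2)'\le2\kappa\|\Xi\|+2\sqrt\beta\,\kappa^2
\]
almost everywhere. Add this to \eqref{Qprime} and use $2\kappa\|\Xi\|-4\|\Xi\|^2\le\kappa^2/4$.
\end{proof}

The coefficient $\frac14$ in \eqref{G} matters. While $\beta$ grows from $\varepsilon$ to order one, $G$ can grow by a factor of about $\varepsilon^{-1/4}$, and it starts from size $\varepsilon^{1/2}$.

\medskip
\noindent\textbf{The proof of Proposition~\ref{prop:ode}.}
We may assume $\eta<1$. Put $a=\eta/10$ and $s_0=-\log\tau_0$. Monotonicity gives $D\le1+\varepsilon$ for $s\ge s_0$, and so
\begin{equation}\label{Qbeta}
 Q\le\varepsilon+\beta,\qquad s\ge s_0 .
\end{equation}
Let $s_1\ge s_0$ be the first time with $\beta\ge\varepsilon$, and let $s_2\ge s_1$ be the first time with $\alpha\le a$. Up to and including $s_1$ we have $Q\le2\varepsilon$, and hence $G\le C\sqrt\varepsilon$ by Lemma~\ref{lem:hermite}.

If $s_1=\infty$, then \eqref{pinch} holds with $\rho=0$. If $s_2=s_0$, then $\kappa^2\le\alpha\le D\le a+\varepsilon$ for all $s\ge s_0$, and \eqref{pinch} holds with $\rho=\infty$.

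In the remaining case we claim that on $[s_1,s_2]$
\begin{equation}\label{boot}
 G\le\varepsilon^{1/5},\qquad\beta\ge\varepsilon/2 .
\end{equation}
As long as \eqref{boot} holds, $Q\le3\beta$ by \eqref{Qbeta}. Then \eqref{beta} gives
\begin{equation}\label{ratio}
 \Bigl|\Bigl(\log\frac\beta\alpha\Bigr)'-1\Bigr|=\frac{|\beta'-\alpha\beta|}{\alpha\beta}\le\frac{C\varepsilon^{1/10}}a\le\frac1{10}
\end{equation}
for small $\varepsilon$. Thus $\beta$ increases, and
\[
 s-s_1\le\frac{10}9\log\frac1{a\varepsilon},\qquad
 \int_{s_1}^s\sqrt\beta\le\frac{10}{9a}\int_0^1\frac{d\beta}{\sqrt\beta}\le\frac3a .
\]
Gronwall's inequality applied to \eqref{G} yields
\[
 G\le C(a)\,\varepsilon^{1/2}\varepsilon^{-5/18}=C(a)\,\varepsilon^{2/9}\le\tfrac12\varepsilon^{1/5}
\]
for small $\varepsilon$. Since $G$ has no upward jumps, this proves the claim, and also that $s_2<\infty$. For $s\ge s_2$ we have $\kappa^2\le\alpha\le D\le2a$ and $Q\le2a$.

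Choose $\rho$ so that $\alpha_\rho=\tau/(\tau+\rho)$ equals $a$ at $s=s_2$. The function $\log((1-\alpha_\rho)/\alpha_\rho)$ has derivative exactly $1$. By \eqref{ratio}, it differs from $\log(\beta/\alpha)$ by at most $C(a)\varepsilon^{1/10}(s_2-s)$ on $[s_1,s_2]$, and both are at most $\log(1/a)-\frac9{10}(s_2-s)$ there. Hence $|\alpha-\alpha_\rho|\le C(a)\varepsilon^{1/10}\le a$ on this interval. For $s<s_1$ we have $\beta<\varepsilon$ and $1-\alpha_\rho\le\varepsilon+a$. For $s>s_2$ both $\alpha$ and $\alpha_\rho$ lie in $[0,2a]$. This proves \eqref{pinch}. \qed

\section{A priori pointwise estimates}\label{sec:W}

In this section we prove Proposition~\ref{prop:W}. By Proposition~\ref{prop:ode} we may assume that \eqref{pinch} holds at every point of the strip, with $\tau_0=\theta$ and with $\eta$ as small as we wish. It is enough to prove \eqref{W} with $C\eta^{1/4}$ in place of $\eta$. Note that
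\begin{equation}\label{Dbound}
 D(z,\tau)\le\frac\tau{\tau+\rho}+\eta,\qquad\tau\le\theta .
\end{equation}
If $\rho(z)>0$, then $z$ is regular by Lemma~\ref{lem:eps}. If $\rho(z)=0$, then $D\ge\alpha\ge1-\eta$ at all scales. Thus $\Sigma=\{\rho=0\}$.

The function $\rho$ need not be smooth, so we replace $1/\rho$ by an average over scales. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$, such that
\begin{equation}\label{chi}
 \int_0^\infty\chi(\alpha_\rho)\frac{d\tau}{\tau^2}=\frac1\rho,\qquad\alpha_\rho=\frac\tau{\tau+\rho}.
\end{equation}
By scaling this is a single condition. It can be met, since it holds for the step function with jump at $\frac12$. Define
\begin{equation}\label{defW}
 W(z)=\int_0^\theta\chi(\alpha(z,\tau))\frac{d\tau}{\tau^2}+\frac1\theta .
\end{equation}

\begin{Lem}\label{lem:W}
The function $W$ is lower semicontinuous, is infinite exactly on $\Sigma$, and is smooth elsewhere. It satisfies \eqref{W1} with $C\eta$ in place of $\eta$, as well as \eqref{W3} and
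\begin{equation}\label{rhoW}
 \rho^{-1}\le3W,\qquad \rho^{-1}\le(1+C\eta)W+3\theta^{-1}.
\end{equation}
\end{Lem}

\begin{proof}
Use $t'=t-\tau$ as the variable of integration in \eqref{defW}. For fixed $t'$, the mean $m=P_{t-t'}F(t')(x)$ is a smooth solution of the heat equation in $z$. Lower semicontinuity follows from Fatou's lemma, and $W=\infty$ where $\rho=0$. Near a regular point the integrand vanishes for $t'$ close to $t$, so $W$ is smooth there.

For fixed $t'$ we have $\nabla m=A/\sqrt{2\tau}$. Therefore
\[
 \heat\alpha=2|\nabla m|^2=\frac{|A|^2}\tau,\qquad |\nabla\alpha|^2=\frac{2|A^Tm|^2}\tau\le\frac{2\kappa^2}\tau\le\frac{2\eta}\tau ,
\]
and
\begin{equation}\label{heatW}
 \heat W=\int_0^\theta\Bigl(\chi'(\alpha)|A|^2-\chi''(\alpha)\tau|\nabla\alpha|^2-2\chi(\alpha)\Bigr)\frac{d\tau}{\tau^3}-\frac1{\theta^2}.
\end{equation}
The last terms in \eqref{defW} and \eqref{heatW} amount to extending the integrals to $\tau=\infty$ with $\chi=1$.

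Suppose that $\rho\le\theta/3$. Outside $[\rho/3,3\rho]$ we have $\alpha_\rho\notin[\frac14,\frac34]$, so $\alpha$ and $\alpha_\rho$ lie in the same interval of constancy of $\chi$. Inside it, $\alpha$ and $|A|^2$ differ from $\alpha_\rho$ by at most $\eta$. Hence $W=(1+O(\eta))/\rho$ and
\[
 \heat W=\int_0^\infty\bigl(\chi'(\alpha_\rho)\alpha_\rho-2\chi(\alpha_\rho)\bigr)\frac{d\tau}{\tau^3}+O(\eta\rho^{-2}).
\]
Since $\tau\partial_\tau\alpha_\rho=\alpha_\rho(1-\alpha_\rho)$, an integration by parts turns the integral into $\int_0^\infty\chi'(\alpha_\rho)\alpha_\rho^2\tau^{-3}d\tau$. This equals $\rho^{-2}$, as we see by differentiating \eqref{chi} in $\rho$. So $\heat W=(1+O(\eta))W^2$.

If $\rho>\theta/3$, the integrands vanish for $\tau<\theta/9$. Then $W\le C/\theta$ and $|\heat W|\le C/\theta^2$.

In both cases \eqref{rhoW} and the first parts of \eqref{W1} and \eqref{W3} follow. Also $|\nabla W|\le C\sqrt\eta\,\rho^{-3/2}\le C\sqrt\eta\,W^{3/2}$. The bounds on $\nabla^iF$ come from \eqref{Dbound} and Lemma~\ref{lem:eps}, applied with $\tau=\frac12\varepsilon_*\min(\rho,\theta)$.
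\end{proof}

So far the ratio $V/W$ is bounded only by a constant that depends on the dimension. The next lemma improves this bound to the constant predicted in \eqref{formalW}.

\begin{Lem}
Estimate \eqref{W2} holds with $C\eta^{1/4}$ in place of $\eta$.
\end{Lem}

\begin{proof}
The number $K=\max(1,\sup V/W)$ is finite by \eqref{W3}. Fix a regular point $z$ and put $W_0=W(z)$. For $\lambda\in(0,1)$ consider
\[
 Y=\Bigl(V-\frac{\lambda K}{W_0}W^2\Bigr)_+ .
\]
On $\{Y>0\}$ we have $W<W_0/\lambda$. So $Y$ is bounded and vanishes near $\Sigma$. Lemma~\ref{lem:W} and the bound $W\ge1/\theta$ give $\heat W^2\ge-CW^3$. With \eqref{bochner} we obtain
\[
 \heat Y\le CK^2W_0^2/\lambda^2
\]
in distributions on the whole strip.

Compare $Y$ with the heat equation over the time $\tau=b/W_0<\theta$, where $b\in(0,1)$. Since $Y\le V$, the contribution of the slice $t-\tau$ is at most $D(z,\tau)/2\tau$. By \eqref{Dbound},
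\begin{equation}\label{improve}
 V(z)\le\frac1{2\rho}+\Bigl(\lambda K+\frac\eta{2b}+\frac{CbK^2}{\lambda^2}\Bigr)W_0 .
\end{equation}

First take $\lambda=\frac14$ and $b=c/K$, with $c$ small. If $\eta$ is below an absolute constant, each term in the bracket is at most $K/4$. By \eqref{rhoW} we get $V/W\le\frac32+\frac34K$ everywhere, and hence $K\le6$. Now take $\lambda=\eta^{1/4}$ and $b=\eta^{3/4}$ in \eqref{improve}, and use the second inequality in \eqref{rhoW}.
\end{proof}

It remains to show that $\mu_t=V\,dx$ for almost every $t$. At a point $z\in\Sigma$ we have $\E|\nabla U|^2\ge\alpha\ge\frac12$ at all small scales. The Gaussian tails are controlled by $\Lambda$. So the integral of $V$ over the parabolic ball of radius $\ell$ about $z$ is at least $c(n,\Lambda)\ell^n$ for all small $\ell$.

By Vitali's covering lemma, the $n$-dimensional parabolic Hausdorff measure of a compact subset of $\Sigma$ is at most a multiple of the integral of $V$ over any neighbourhood of that subset. Hence $\Sigma$ is Lebesgue null, and then its $n$-dimensional measure is zero as well. The measure $\mu_t\,dt$ gives mass at most $C(n,\Lambda)\ell^n$ to parabolic balls of radius $\ell$, so it does not charge $\Sigma$. Outside $\Sigma$ it equals $V\,dx\,dt$. This completes the proof of Proposition~\ref{prop:W}.

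\section{A priori estimates for tangent flows}\label{sec:tangent}

In this section $U(y)$ is the profile of a tangent flow at a singular point, $v=|\nabla U|^2$, and $H^1$ is the Gaussian Sobolev space. The quantities $m$, $D$ and $Q$ are taken about the origin, so they are constants. We have
\begin{equation}\label{profile}
 LU+vU=0,\qquad \E\,vU=0,\qquad D\ge\varepsilon_* .
\end{equation}
We use the notation $\J(f)=\E(|\nabla f|^2-v|f|^2)$ for scalar functions as well as for fields.

\begin{Lem}\label{lem:hardy}
For each $\nu>0$ there is $\varepsilon(\nu)>0$ such that, if $Q\le\varepsilon(\nu)$, then $\mu_t=V\,dx$ for almost every $t$ and
\begin{equation}\label{hardy}
 \J(f)\ge(1-\nu)\|\nabla f\|^2-(1+\nu)\|f\|^2,\qquad f\in H^1 .
\end{equation}
Moreover, let $w$ be one of the fields
\[
 y\cdot\nabla U,\qquad \partial_eU\ \ (e\in\R^n),\qquad Sy\cdot\nabla U\ \ (S\text{ skew-symmetric}),
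\]
and let $\lambda=2,1,0$ respectively. Then $w\in H^1$, and
\begin{equation}\label{eigen}
 \J(w,\tilde w)=-\lambda\,\E\,w\cdot\tilde w\qquad\text{for all }\tilde w\in H^1\text{ with }\tilde w\cdot U=0 .
\end{equation}
\end{Lem}

\begin{proof}
For a fixed centre $z$, the quantities $\alpha(z,\tau)$ and $D(z,\tau)$ tend to their values at the origin as $\tau\to\infty$. By Proposition~\ref{prop:ode} the deficit is therefore small at all centres and scales. So Proposition~\ref{prop:W} applies, with any prescribed $\eta$, for every $t_0<0$.

At the origin $D\ge\varepsilon_*$ forces $\rho=0$ in \eqref{pinch}. Hence $\alpha(z,\tau)>\frac23$ for large $\tau$, and \eqref{defW} is locally independent of $t_0$ once $t_0$ is sufficiently negative. The resulting function is positive and self-similar,
\[
 W(x,t)=\frac{\Omega(x/\sqrt{-2t})}{-2t}.
\]
On the regular set $\{\Omega<\infty\}$, the estimates \eqref{W} with $\theta=\infty$ become
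\[
 2\Omega-L\Omega\ge(1-\eta)\Omega^2,\qquad|\nabla\Omega|^2\le\eta\Omega^3,\qquad2v\le(1+\eta)\Omega ,
\]
and $|\nabla^iU|\le C(i,n,k,\Lambda)\Omega^{i/2}$.

For $q=\eta^{-1/2}$ these give $-L\Omega^q\ge q\bigl((1-\sqrt\eta)\Omega-2\bigr)\Omega^q$. Multiply by $f^2\Omega^{-q}$ and integrate by parts. We get
\begin{equation}\label{Omega}
 (1-\sqrt\eta)\,\E\,\Omega f^2\le2\|f\|^2+\sqrt\eta\,\|\nabla f\|^2
\end{equation}
for Lipschitz functions $f$ compactly supported in the regular set.

Let $g=\min(\Omega^3,M^6\Omega^{-3})$. Then $|\nabla g|^2\le9\eta\,\Omega g^2$, and $\Omega g^2$ is bounded. Apply \eqref{Omega} to $(g-b)_+$ times a cut-off at infinity, remove the cut-off, and let $b\to0$. For small $\eta$ this gives
\[
 \E\,\Omega g^2\le4\,\E g^2\le\tfrac12\E\,\Omega g^2+C .
\]
Letting $M\to\infty$, we find $\E\,\Omega^7<\infty$.

It follows that the derivatives of $U$ up to third order, multiplied by any polynomial, are square integrable. It also follows that the cut-offs $\zeta(\Omega/M)$, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty]$, tend to $1$ in $H^1$. Indeed, their squared gradients are at most $C\Omega\mathbf 1_{\{\Omega\ge M\}}$. Using these cut-offs we see that $v$ and the three fields belong to $H^1$, and that functions compactly supported in the regular set are dense in $H^1$. Now \eqref{hardy} follows from \eqref{Omega} and $2v\le(1+\eta)\Omega$.

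Finally, differentiating \eqref{profile} shows that $Lw+vw-\lambda w$ is parallel to $U$ on the regular set. Together with the density just proved, this gives \eqref{eigen}.
\end{proof}

\noindent\textbf{The proof of Proposition~\ref{prop:rigid}.}
Apply Lemma~\ref{lem:hardy} with $\nu=\frac1{10}$. For $w=y\cdot\nabla U$ we have $\J(w)=-2\|w\|^2$, so \eqref{hardy} forces $w=0$. Thus $U$ is homogeneous of degree zero. Discard the directions $e$ with $\partial_eU=0$, and regard $U$ as a map on the remaining space $\R^d$. It is not constant, since $\E v=D>0$. The conclusions of Lemma~\ref{lem:hardy} remain valid on $\R^d$.

\emph{The scalar spectrum.} For $0\ne e\in\R^d$ the field $w=\partial_eU$ is nonzero and has $\J(w)=-\|w\|^2$. By \eqref{hardy}, $\|\nabla w\|^2\le\frac19\|w\|^2$. The Poincar\'e inequality then shows that $Ae=\E w\ne0$. So $A$ has rank $d$, and the components of $U$ span a space of dimension at least $d$.

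These components lie in the kernel of the scalar operator $H=-L-v$. By \eqref{hardy} this operator has form domain $H^1$ and discrete spectrum. On $\R^d$ the $(d+2)$-th eigenvalue of $-L$ is $2$. Hence, by \eqref{hardy} and the min-max principle, $H$ has at most $d+1$ nonpositive eigenvalues. At least one is negative, because $\J(1)<0$. It follows that $H$ has exactly one negative eigenvalue, with eigenfunction $\phi$, and that its kernel has dimension exactly $d$. In particular $U$ takes values in a $d$-dimensional subspace of $\R^{k+1}$, which we identify with $\R^d$.

\emph{Symmetry.} The form $\J$ is nonnegative on fields with $\E\,\phi w=0$. It is negative definite on the $d$-dimensional space $\mathcal T=\{\partial_eU\}$. So the map $w\mapsto\E\,\phi w$ is an isomorphism from $\mathcal T$ to $\R^d$.

Let $X=Sy\cdot\nabla U$ with $S$ skew-symmetric, and choose $w\in\mathcal T$ with $\E\,\phi(X+w)=0$. By \eqref{eigen},
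\[
 0\le\J(X+w)=\J(w)=-\|w\|^2 .
\]
Hence $w=0$. Thus $X$ is orthogonal to $\phi$ and $\J(X)=0$, which means that $HX=0$. On the other hand, differentiating \eqref{profile} gives $HX=(Sy\cdot\nabla v)U$. So $v$ is invariant under all rotations. Being homogeneous, it is a constant multiple of $|y|^{-2}$.

By \eqref{profile} the components of $U$ are then spherical harmonics of a single degree on $S^{d-1}$. The degree is one, because $A=\E\,Uy^T\ne0$. So $U=Oy/|y|$ with $O$ linear, and $|U|=1$ shows that $O$ is orthogonal. \qed

\medskip
It remains to show that stability makes the deficit small. The main point is a Kato inequality whose gain does not degenerate as $n\to\infty$, provided that $\nabla U$ is far from having rank one.

\medskip
\noindent\textbf{The proof of Proposition~\ref{prop:stable}.}
Let $f$ be Lipschitz and compactly supported where $U$ is smooth. Insert $w=f\,(\xi-(\xi\cdot U)U)$ in \eqref{stable} and sum over an orthonormal basis of vectors $\xi\in\R^{k+1}$. We have
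\[
 \sum|w|^2=kf^2,\qquad\sum|\nabla w|^2=k|\nabla f|^2+2vf^2,\qquad\sum(\E\,w\cdot Z)^2\le\|f\|^2 .
\]
Therefore
\begin{equation}\label{scalar}
 \Bigl(1-\frac2k\Bigr)\E\,vf^2\le\|\nabla f\|^2+\Bigl(1+\frac1k\Bigr)\|f\|^2 .
\end{equation}

The singular set of $U$ has zero $\mathcal H^{n-4}$ measure, and $\int_{B_\ell}v\le C(n,\Lambda)\ell^{n-2}$. Covering this set by small balls, we obtain admissible cut-offs $0\le\zeta\le1$ which tend to $1$ almost everywhere and satisfy $\E(1+v)|\nabla\zeta|^2\to0$. Below, $o(1)$ refers to this limit. The choice $f=\zeta$ gives
\begin{equation}\label{Dupper}
 D=\E v\le\frac{k+1}{k-2}.
\end{equation}
Since $Q=D-1+|m|^2$, it now suffices to prove that $|m|\le Ck^{-1/4}$.

Let $B_{ij}$ be the part of $\partial_i\partial_jU$ tangent to the sphere, let $h_{ij}=\partial_iU\cdot\partial_jU$, and let $\sigma=\max_{|e|=1}|\partial_eU|$. Then $\sigma^2\le v$, $\sigma^4\le|h|^2$, and $|\nabla\sigma|\le|B|$ almost everywhere. The Bochner formula reads
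\begin{equation}\label{boch2}
 \tfrac12Lv=|B|^2+|h|^2+v-v^2 .
\end{equation}
For a unit vector $e$, the symmetry of $B$ gives
\[
 \tfrac12\partial_ev=\sum_{i,j}B_{ij}\cdot\tfrac12(e_j\partial_iU+e_i\partial_jU).
\]
The second tensor has squared norm $\frac12(v+|\partial_eU|^2)$. Hence, where $v>0$,
\begin{equation}\label{kato}
 |\nabla\sqrt v|^2\le\frac12\Bigl(1+\frac{\sigma^2}v\Bigr)|B|^2\le|B|^2 .
\end{equation}

Define the nonnegative quantity
\[
 \mathcal K=\E\,\zeta^2\bigl(|B|^2-|\nabla\sqrt v|^2+|h|^2\bigr).
\]
For $f=\zeta\sqrt v$, an integration by parts gives $\|\nabla f\|^2=\E\,\zeta^2(|\nabla\sqrt v|^2-\frac12Lv)+o(1)$. So \eqref{scalar} and \eqref{boch2} imply
\begin{equation}\label{K1}
 \mathcal K\le\frac2k\,\E\,\zeta^2v^2+\frac Dk+o(1).
\end{equation}

To bound the first term on the right we use stability a second time, with the function $g=(\sqrt v-2\sigma)_+$. Where $g>0$, inequality \eqref{kato} gives $|\nabla\sqrt v|^2\le\frac58|B|^2$, and therefore
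\[
 |\nabla g|^2\le9|B|^2\le24\bigl(|B|^2-|\nabla\sqrt v|^2\bigr).
\]
Consequently
\begin{equation}\label{K2}
 \|\nabla(\zeta g)\|^2\le48\,\mathcal K+o(1),
\end{equation}
and \eqref{scalar} with $f=\zeta g$ gives $\E\,\zeta^2vg^2\le C(\mathcal K+D)+o(1)$. From $v\le2g^2+8\sigma^2$ we get $v^2\le4vg^2+64\sigma^4$. Thus
\[
 \E\,\zeta^2v^2\le C(\mathcal K+D)+o(1).
\]
Insert this in \eqref{K1}. Since $\mathcal K$ is finite, for $k$ above an absolute constant we obtain $\mathcal K\le C/k+o(1)$.

Now pass to the limit in the cut-offs. The definition of $\mathcal K$ gives $\E\,\sigma^4\le C/k$, while \eqref{K2} and the Poincar\'e inequality give $\operatorname{Var}g\le C/k$. As $|\sqrt v-g|\le2\sigma$, the function $\sqrt v$ is within $Ck^{-1/4}$ of a constant in $L^2$. With \eqref{Dupper} this yields $\E|v-D|\le Ck^{-1/4}$. Finally, by \eqref{profile},
\[
 \varepsilon_*|m|\le D|m|=|\E(D-v)U|\le Ck^{-1/4}.
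\]
This is the required bound on $m$. \qed

\end{document}
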